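\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mc}{\mathcal}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\dep}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\B}{B}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremb}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
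\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Coamenability and a characterisation of\\ Drinfeld--Jimbo quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that a compact matrix quantum group is a Drinfeld--Jimbo deformation of a compact connected Lie group, twisted along the maximal torus, if and only if it is coamenable, its Hopf algebra has no zero divisors, and its largest quantum subgroup of Kac type is a connected Lie group. Nothing is assumed about the fusion rules: the highest weights and the root system are constructed from the Kesten criterion. As a consequence we identify a class of type I discrete quantum groups, with no unimodularity assumption.
\end{abstract}
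\tableofcontents

\section{Introduction}
The Drinfeld--Jimbo deformations $K_q$ of compact connected Lie groups are the examples from which the theory of compact quantum groups grew. They are coamenable \cite{Ban}, their $\mathrm{C}^*$-algebras are of type I \cite{LS}, and their Haar states are not tracial unless $q=1$. They are defined by generators and relations which are read off from a root system. It is natural to ask whether they can be recognised among all compact quantum groups by intrinsic properties.

In \cite{Kra} Krajczok expressed coamenability of type I quantum groups with finite dimensional irreducible representations through the spectra of the operators of tensoring with a representation. For compact quantum groups this is the Kesten criterion of \cite{Ban,HI}, see \cite[Theorem 2.7.10]{NT}. Much less is known about what coamenability, or the type I property, says about the structure of a quantum group. Banica and Chirvasitu \cite{BC} looked for a quantum version of Thoma's description of type I discrete groups. At the end of \cite[Section 3]{BC} they ask for the structure of compact quantum groups with type I $\mathrm{C}^*$-algebra outside the Kac case.

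Every compact quantum group has a largest closed quantum subgroup of Kac type \cite{Sol,Tom}, which we call its \emph{Kac part}. Coamenable quantum groups of Kac type include the duals of all amenable groups, so any classification must restrict the Kac part. We also need a form of connectedness, and we use the absence of zero divisors in the Hopf algebra $\OO(\GG)$. This property is called irreducibility in \cite{DPR}; for compact groups it is equivalent to connectedness.

We write $K_q^F$ for the twist of $K_q$ by a $2$-cochain $F$ on the weight lattice, as in \cite{LS,NY1}. Each simple factor of $K$ has its own parameter in $(0,1]$, and undeformed factors are not twisted (see Section \ref{secDJ}). Our main result is the following (Theorem \ref{main}).

\begin{theoremb}
For a compact matrix quantum group $\GG$ the following conditions are equivalent:
\begin{enumerate}[label=\arabic*)]
\item $\GG$ is coamenable, $\OO(\GG)$ has no zero divisors, and the Kac part of $\GG$ is a connected Lie group.
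\item $\GG$ is isomorphic to $K_q^F$ for a compact connected Lie group $K$.
\end{enumerate}
\end{theoremb}

It gives a partial answer to the question of Banica and Chirvasitu (Theorem \ref{typeI}).

\begin{theoremb}
Let $\GG$ be a compact matrix quantum group such that $\mathrm{C}^u(\GG)$ is of type I and $\OO(\GG)$ has no zero divisors. Assume that the finite dimensional irreducible representations of $\mathrm{C}^u(\GG)$ are characters and form a connected group. Then $\GG$ is isomorphic to some $K_q^F$.
\end{theoremb}

The recognition theorems known to us start with a part of the Lie structure already in place. Neshveyev and Yamashita \cite{NY2}, building on Kazhdan and Wenzl \cite{KW}, classified the non-Kac compact quantum groups with the fusion rules and the dimensions of $SU(n)$. Rosso \cite{Ros} and Andruskiewitsch and Schneider \cite{AS} characterised quantised enveloping algebras, and their positive parts, in the setting of pointed Hopf algebras, where skew-primitive elements are available from the outset. In our situation most of the work goes into producing such elements. Once we have them, we use a lemma of Rosso in the way it is used in \cite{Ros,AS}.

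Two other ideas have predecessors. The Kac part appears at infinity in the work on Poisson boundaries \cite{Izu,INT,Tom,NY2}, under additional assumptions such as commutativity of the fusion rules. Section \ref{sectop} gives a norm estimate of this kind, valid for every coamenable compact matrix quantum group. The localisation in Section \ref{secJ} imitates the known description of the big cell of $K_q$ \cite[Chapter 9]{Jos}.

The paper is arranged as follows. In Section \ref{sectop} we find a superharmonic function on $\Irr(\GG)$ and combine it with the Kesten criterion. In Section \ref{sechw} we show that irreducible representations are determined by highest weights. Sections \ref{secstab} and \ref{sectensor} describe representations with large highest weight. In Section \ref{secJ} we prove that the powers of the ideal defining the Kac part intersect trivially. This produces the skew-primitive elements, and in Section \ref{secder} we find their relations. The two theorems are proved in Section \ref{secmain}. We end with examples and an appendix containing two auxiliary lemmas.

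\section{Conventions}
\subsection{Compact quantum groups}
Throughout, $\GG$ is a compact matrix quantum group with Hopf $*$-algebra $\OO=\OO(\GG)$, counit $\eps$, antipode $S$ and Haar state $h$. We put $\OO^+=\ker\eps$. The facts below can be found in \cite{NT}.

Representations are finite dimensional and unitary, and we use one letter for a representation and its Hilbert space. The linear dual $\UU=\OO^*=\prod_{X\in\Irr(\GG)}\B(X)$ is a $*$-algebra acting on every representation. Its coproduct $\hD$ describes the action on tensor products, and its antipode is denoted by $\widehat S$. The coefficient $u_{\xi,\eta}\in\OO$ is defined by $\omega(u_{\xi,\eta})=\langle\xi\,|\,\omega\eta\rangle$ for $\omega\in\UU$.

The Woronowicz character $\rho\in\UU$ is positive and group-like. It satisfies $\widehat S^2=\Ad\rho$ and $\Tr_U\rho=\Tr_U\rho^{-1}=d(U)$, the quantum dimension. Take an orthonormal basis $(\zeta_i)$ of $U$ with $\rho\zeta_i=\rho_i\zeta_i$. Then $\sum_i\rho_i^{1/2}\zeta_i\otimes\ov{\zeta_i}\in U\otimes\ov U$ is invariant, and
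\begin{equation}\label{eqKMS}
\sum_j\rho_i\rho_j^{-1}u_{ij}^*u_{ij}=1,\qquad h(u_{ij}x)=\rho_i\rho_j\,h(xu_{ij})\quad(x\in\OO).
\end{equation}
If $U$ is irreducible, then
\begin{equation}\label{eqorth}
h(u_{ij}u_{kl}^*)=\delta_{ik}\delta_{jl}\,\rho_j/d(U),\qquad h(u_{ij}^*u_{kl})=\delta_{ik}\delta_{jl}\,\rho_i^{-1}/d(U).
\end{equation}
For irreducible $X$ and $A\in\End_\GG(X\otimes W)$ we have the partial trace formula
\begin{equation}\label{eqpt}
(\id\otimes\Tr)\bigl((1\otimes\rho)A\bigr)=d(X)^{-1}\Tr_{X\otimes W}(\rho A)\,1_X.
\end{equation}
If $X'\subseteq X\otimes W$ is irreducible, then $X\subseteq X'\otimes\ov W$, so $d(X')\ge d(X)/d(W)$. In particular $X\otimes W$ has at most $d(W)^2$ irreducible summands.

Coamenability enters only through the Kesten criterion \cite[Theorem 2.7.10]{NT}: $\GG$ is coamenable if and only if for every $W$ the operator $\mc L_W$ on $\ell^2(\Irr(\GG))$ with matrix entries $\dim\Hom_\GG(X',X\otimes W)$ has norm $\dim W$.

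\subsection{The Kac part}
For $s\in\RR$ let $\OO_s$ be the eigenspace of $S^2$ with eigenvalue $e^s$. Thus $u_{ij}\in\OO_s$ with $e^s=\rho_i/\rho_j$, and $\OO=\bigoplus_s\OO_s$ is a graded algebra. Let $J$ be the ideal generated by all $\OO_s$ with $s\ne0$. It is a Hopf $*$-ideal, generated by finitely many homogeneous elements, and
\[
J=J_0\oplus\bigoplus_{s\neq0}\OO_s,\qquad J_0=J\cap\OO_0\subseteq J^2.
\]
The Kac part $L$ of $\GG$ is given by $\OO(L)=\OO/J$. Every $*$-character of $\OO$ vanishes on $J$, since the $*$-characters form a classical subgroup.

\subsection{Twisted Drinfeld--Jimbo deformations}\label{secDJ}
Let $K$ be a compact connected Lie group with maximal torus $T$, weight lattice $P=\widehat T$, root lattice $Q$, simple roots $\alpha_i$ and simple coroots $H_i$. Put $a_{ij}=\alpha_j(H_i)$ and choose $q_i\in(0,1]$ with $q_i^{a_{ij}}=q_j^{a_{ji}}$. The set $I=\{i\,|\,q_i<1\}$ is a union of components of the Dynkin diagram. Let $K_0\supseteq T$ be the connected subgroup with simple roots $\alpha_i$, $i\notin I$. For $i\in I$ the root $\alpha_i$ extends to a character of $K_0$, and we put $k_i=q_i^{H_i}$.

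A representation of $K_q$ is a representation of $K_0$ together with operators $e_i$, $i\in I$, such that
\begin{equation}\label{eqDJ}
l\,e_i\,l^{-1}=\alpha_i(l)e_i\quad(l\in K_0),\qquad e_ie_j^*-q_i^{-a_{ij}}e_j^*e_i=\delta_{ij}(1-k_i^2).
\end{equation}
Tensor products are given by $\hD_q(e_i)=e_i\otimes1+k_i\otimes e_i$. These are the relations of \cite[Section 2.4]{NT} with rescaled generators. The quantum Serre relations hold automatically in every representation, because the Serre elements kill highest weight vectors and commute with the usual lowering generators. The irreducible representations have the same highest weights and characters as those of $K$.

Let $F\colon P\times P\to\TT$ satisfy $F(\mu,0)=F(0,\mu)=1$. Assume that $F$ is invariant in each variable under translation by the roots of $K_0$, and that its coboundary is invariant in each variable under translation by $Q$. Then $F\hD_q(\cdot)F^*$ is the coproduct of the dual of a compact quantum group \cite{NY1}, which we denote by $K_q^F$. Cocycles $F$ give the twists of \cite{LS}.

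\section{Coamenability and the top of a representation}\label{sectop}
For a representation $U$ let $\Lambda_U\in\End_\GG(U)$ act on each irreducible subrepresentation $X$ as the scalar $\log\|\rho|_X\|$. The operator
\[
N_U=\Lambda_U-\log\rho
\]
is positive, and we call its eigenvalues \emph{depths}. Let $U^{\tp}$ be its kernel and $p_U$ the projection onto $U^{\tp}$. These operators are compatible with all intertwiners. Put $\gamma(U)=\Tr e^{-N_U}$. This quantity is additive, and for irreducible $X$ it equals $d(X)/\|\rho|_X\|$. For irreducible $X$ define
\[
\delta_W(X)=\dim W-\frac{\gamma(X\otimes W)}{\gamma(X)}.
\]

\begin{lemma}\label{lemdelta}
Let $X$ be irreducible and let $W$ be any representation.
\begin{enumerate}[label=\arabic*)]
\item $(\id\otimes\Tr)\bigl((p_X\otimes1)(1-e^{-N_{X\otimes W}})(p_X\otimes1)\bigr)=\delta_W(X)\,p_X$. In particular $\delta_W(X)\ge0$.
\item $\|N_{X\otimes W}(p_X\otimes1)\|^2\le C_W\,\delta_W(X)$, where $C_W$ does not depend on $X$.
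\item If $Z\subseteq U\otimes X$ is irreducible and $Z^{\tp}\subseteq U^{\tp}\otimes X^{\tp}$, then $\delta_W(Z)\le\delta_W(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(p_X\otimes1)e^{-N_{X\otimes W}}=\|\rho|_X\|\,(p_X\otimes\rho)e^{-\Lambda_{X\otimes W}}$. Hence 1) is formula \eqref{eqpt} for $A=e^{-\Lambda_{X\otimes W}}$.

Let $c=\|\log\rho|_W\|$ and regard $\Lambda_X$ as a number. By Frobenius reciprocity,
\begin{equation}\label{eqLam}
\|\Lambda_{X\otimes W}-\Lambda_X\|\le c.
\end{equation}
So $X^{\tp}\otimes W$ lies in the spectral subspace of $N=N_{X\otimes W}$ corresponding to $[0,2c]$, where $N^2\le C(1-e^{-N})$. The norm of a positive operator on $X\otimes W$ is at most $\dim W$ times the norm of its partial trace, so 2) follows from 1).

For any $Y$ we have $\Lambda_{U\otimes Y}\le\Lambda_U\otimes1+1\otimes\Lambda_Y$. The two sides commute with each other and with $\rho$, hence $e^{-N_{U\otimes Y}}\ge e^{-N_U}\otimes e^{-N_Y}$. Take $Y=X\otimes W$, apply the partial trace over $W$ and evaluate on a unit vector of $Z^{\tp}$. By 1) this gives $\dim W-\delta_W(Z)\ge\dim W-\delta_W(X)$.
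\end{proof}

\begin{definition}
A sequence $(X_n)$ of irreducible representations is \emph{regular} if $\delta_W(X_n)\to0$ for every representation $W$.
\end{definition}

\begin{proposition}\label{propreg}
If $\GG$ is coamenable, then a regular sequence exists.
\end{proposition}

\begin{proof}
Let $W$ be self-conjugate and put $\delta=\inf_X\delta_W(X)$. The matrix $\mc L_W$ is symmetric with nonnegative entries, and $\mc L_W\gamma\le(\dim W-\delta)\gamma$. The Schur test gives $\|\mc L_W\|\le\dim W-\delta$, so $\delta=0$ by the Kesten criterion. Since $\delta_W$ is nonnegative and additive in $W$, and $\Irr(\GG)$ is countable, the claim follows.
\end{proof}

Along a regular sequence, intertwiners of the Kac part are approximated by intertwiners of $\GG$.

\begin{proposition}\label{propj}
Let $(X_n)$ be regular and let $W$ be a representation. For large $n$ there are unital $*$-homomorphisms $j_n\colon\End_L(W)\to\End_\GG(X_n\otimes W)$ such that
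\[
\|(j_n(t)-1\otimes t)(p_{X_n}\otimes1)\|\to0\qquad(t\in\End_L(W)).
\]
\end{proposition}

\begin{proof}
Write $p_n=p_{X_n}\otimes1$. Call a linear map $t\colon W\to W'$ \emph{approximable} if there is a bounded sequence $A_n\in\Hom_\GG(X_n\otimes W,X_n\otimes W')$ with $(A_n-1\otimes t)p_n\to0$ and $(A_n^*-1\otimes t^*)p_n\to0$. Approximable maps are closed under linear combinations, composition, adjoints and $t\mapsto t\otimes1$. Intertwiners of $\GG$ are approximable. So is $\log\rho|_W$: take $A_n=\Lambda_{X_n\otimes W}-\Lambda_{X_n}$ and use \eqref{eqLam} and Lemma \ref{lemdelta}. Hence $1\otimes\log\rho|_W=\log\rho|_{W'\otimes W}-\log\rho|_{W'}\otimes1$ is approximable too.

The intertwiners of $\GG$ and the operators $1\otimes\log\rho|_W\otimes1$ generate, under composition and linear combinations, a concrete $\mathrm{C}^*$-tensor category. By Tannaka--Krein duality \cite{Wor} it consists of all intertwiners of the quantum subgroup obtained by declaring each $\log\rho|_W$ to be an intertwiner. These relations read $(\log\rho_i-\log\rho_j)u_{ij}=0$, so the subgroup is $L$. Thus every $t\in\End_L(W)$ is approximable.

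The sequence $(A_n)$ is unique up to a null sequence. Indeed, if $X$ is irreducible and $A\in\End_\GG(X\otimes W)$, then $A^*A\ge\|A\|^2e$ for the projection $e$ onto some irreducible $X'\subseteq X\otimes W$. Evaluating \eqref{eqpt} on a unit vector $\xi\in X^{\tp}$ we get
\[
\frac{\|A\|^2}{d(W)}\le\|A\|^2\frac{d(X')}{d(X)}\le\sum_i\rho_i\|A(\xi\otimes\zeta_i)\|^2\le d(W)\|A(p_X\otimes1)\|^2.
\]
Therefore $t\mapsto(A_n)$ is a unital $*$-homomorphism into the algebra of bounded sequences modulo null sequences. Its domain is finite dimensional, so it lifts to a sequence of $*$-homomorphisms, which are unital for large $n$.
\end{proof}

\section{Highest weights}\label{sechw}
From here until the end of Section \ref{secder} we assume that \emph{$\GG$ is coamenable, $\OO$ has no zero divisors and $L$ is a compact connected Lie group}.

The complexification $L_\CC$ is a group of group-like elements of $\UU$, and $\rho$ lies in its centre. Fix a maximal torus $T\subseteq L$. Put $P=\widehat T$ and $\ell(\mu)=\log\mu(\rho)$ for $\mu\in P$. Choose a translation invariant total order on $P$ such that $\ell(\mu)>0$ implies $\mu>0$. It determines the positive roots of $L$, and we write $\sigma_\mu$ for the irreducible representation of $L$ with highest weight $\mu$. Weight spaces are denoted by $U[\mu]$.

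\begin{proposition}\label{prophw}
The largest weight of an irreducible representation of $\GG$ has multiplicity one and determines the representation.
\end{proposition}

\begin{proof}
For a nonzero representation $U$ let $U^+$ be the weight space of its largest weight, and let $A_U$ be the span of the $u_{\xi,\eta}$ with $\xi,\eta\in U^+$. It suffices to show that $\dim A_U=1$ for all $U$, reducible or not. Note that $A_XA_U=A_{X\otimes U}$, and that $\dim A_U$ is the dimension of the commutant of $\End_\GG(U)|_{U^+}$ in $\B(U^+)$.

As $L$ is connected, $\End_L(U)$ has a simple summand which restricts isomorphically onto $\B(U^+)$. Let $e$ be its unit. Take a regular sequence and put $X=X_n$ with $n$ large. The projection $j_n(e)$ preserves $(X\otimes U)^+=X^+\otimes U^+$. Since $X^+\subseteq X^{\tp}$, its restriction to this space is close to the identity, hence equal to it. So $\End_\GG(X\otimes U)$, restricted to $X^+\otimes U^+$, contains a unital copy of $\B(U^+)$. Consequently
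\[
\dim A_XA_U\le(\dim X^+)^2=\dim A_X.
\]
Let $y,y'\in A_U$ be nonzero. Right multiplications by $y$ and $y'$ are injective, hence bijective, maps $A_X\to A_XA_U$. For some $c\in\CC$ right multiplication by $y-cy'$ is therefore not injective, and $y=cy'$.
\end{proof}

Let $P^+\subseteq P$ be the monoid of largest weights. For $\mu\in P^+$ let $V_\mu$ be the corresponding irreducible representation and $\xi_\mu\in V_\mu[\mu]$ a unit vector. There is a unique intertwiner $V_\mu\otimes V_\nu\to V_{\mu+\nu}$ sending $\xi_\mu\otimes\xi_\nu$ to $\xi_{\mu+\nu}$. It is a coisometry, and we write it as $\xi\otimes\eta\mapsto\xi\cdot\eta$. This product is associative. It has no zero divisors, because
\[
u_{\xi_\mu,\xi}\,u_{\xi_\nu,\eta}=u_{\xi_{\mu+\nu},\,\xi\cdot\eta}.
\]
Put $V_\mu(\beta)=V_\mu[\mu-\beta]$; its vectors have depth $\ell(\beta)$. Multiplication by $\xi_\nu$ gives
\begin{equation}\label{eqmono}
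\dim V_\mu(\beta)\le\dim V_{\mu+\nu}(\beta)\qquad(\mu,\nu\in P^+).
\end{equation}
Choose an orthonormal basis of $V_\nu$ consisting of vectors $\zeta_i\in V_\nu(\beta_i)$ and containing $\xi_\nu$. Formula \eqref{eqpt}, applied to the projection onto $V_{\mu+\nu}$, reads
\begin{equation}\label{eqsum}
\sum_ie^{-\ell(\beta_i)}\|\xi\cdot\zeta_i\|^2=\frac{\gamma(V_{\mu+\nu})}{\gamma(V_\mu)}\|\xi\|^2\qquad(\xi\in V_\mu).
\end{equation}

The group $P'=P^+-P^+$ is generated by finitely many elements of $P^+$. Let $\lambda$ be their sum, and fix a norm on $P\otimes\RR$. There is $c>0$ such that
\begin{equation}\label{eqcone}
n\lambda+\nu\in P^+\qquad(\nu\in P',\ |\nu|\le cn).
\end{equation}
We write $\mu_n\to\infty$ if for each $k$ we eventually have $\mu_n\in k\lambda+P^+$. In that case also $\mu_n+\nu\to\infty$ for $\nu\in P'$. A statement holds \emph{for large $\mu$} if it holds on some set $k\lambda+P^+$.

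Let $\Sigma$ be the monoid generated by those $\beta$ for which $V_\lambda(\beta)\ne0$. By \eqref{eqmono} and \eqref{eqcone}, $V_\mu(\beta)=0$ unless $\beta\in\Sigma$. The finitely many nonzero generators of $\Sigma$ are positive in our order, so they lie in an open half-space. Hence each set $\Sigma\cap(\beta-\Sigma)$ is finite. All depths belong to $\ell(\Sigma)$, and this set has finitely many points in each bounded interval. Fix $s_0>0$ such that every nonzero depth is at least $s_0$.

\begin{lemma}\label{lembasic}
\begin{enumerate}[label=\arabic*)]
\item If $\mu_n\to\infty$, then $(V_{\mu_n})$ is regular.
\item For every $W$ there is a finite set $\Phi\subseteq P'$ such that, for all $\mu\in P^+$, the irreducible summands of $V_\mu\otimes W$ and of $W\otimes V_\mu$ are of the form $V_{\mu+\nu}$ with $\nu\in\Phi$.
\item If $X_n=V_{\mu_n}$ is a regular sequence, then $(1-p_{X_n\otimes W})(p_{X_n}\otimes1)\to0$. In particular $\xi_{\mu_n}\cdot\zeta\to0$ for every $\zeta\in V_\nu$ of positive depth.
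\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lemdelta} gives $\delta_W(V_{\nu+\mu})\le\delta_W(V_\mu)$, so 1) follows from Proposition \ref{propreg}. If $V_{\mu+\nu}$ is a summand as in 2), Frobenius reciprocity yields $\nu=\omega-\beta=\omega'+\beta'$, where $\omega,\omega'$ are weights of $W$ and $\beta,\beta'\in\Sigma$. This leaves finitely many possibilities. Point 3) follows from Lemma \ref{lemdelta} and the inequality $N_U^2\ge s_0^2(1-p_U)$.
\end{proof}

\section{Stabilisation of weight multiplicities}\label{secstab}

\begin{lemma}\label{lemratio}
We have $\gamma(V_{(n+1)\lambda})/\gamma(V_{n\lambda})\to1$.
\end{lemma}

\begin{proof}
We first show that $\dim V_{n\lambda}$ grows subexponentially. Fix $k$, and let $W$ be a representation of $\GG$ whose restriction to $L$ contains $\sigma_{k\lambda}$ with multiplicity $m>0$. Apply Proposition \ref{propj} to the sequence $(V_{n\lambda})$ and to $W\oplus V_{k\lambda}$. Let $e$ be the projection onto the $L$-span of $\xi_{k\lambda}$. For large $n$ the projection $j_n(e)$ does not kill $\xi_{n\lambda}\otimes\xi_{k\lambda}$, so its range contains $V_{(n+k)\lambda}$. There are $m+1$ pairwise orthogonal projections equivalent to $e$, while $V_{n\lambda}\otimes V_{k\lambda}$ contains $V_{(n+k)\lambda}$ only once. Hence $V_{n\lambda}\otimes W$ contains it at least $m$ times, and
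\[
\limsup_{n\to\infty}\frac1n\log\dim V_{n\lambda}\le\frac1k\log\frac{\dim W}{m}.
\]
By Lemma \ref{lemLie} the right hand side can be made arbitrarily small.

Now use \eqref{eqsum} with $\xi=\xi_{n\lambda}$ and $\nu=\lambda$. The ratio in the statement is at least $1$. It is nonincreasing in $n$, because $\xi_{(n+1)\lambda}\cdot\zeta=\xi_\lambda\cdot(\xi_{n\lambda}\cdot\zeta)$. As $\gamma\le\dim$, its limit must be $1$.
\end{proof}

\begin{lemma}\label{lemcount}
Let $(\mu_n),(\nu_n)$ be sequences in $P^+$ such that $\gamma(V_{\mu_n+\nu_n})/\gamma(V_{\mu_n})\to1$ and $\sup_n\dim V_{\nu_n}(\beta)<\infty$ for all $\beta$. Then for each $\beta\in\Sigma$ the map
\[
r_n\colon V_{\mu_n}(\beta)\ni\xi\mapsto\xi\cdot\xi_{\nu_n}\in V_{\mu_n+\nu_n}(\beta)
\]
is bijective for large $n$, and $\|1-r_n^*r_n\|\to0$.
\end{lemma}

\begin{proof}
We use induction on the size of $\Sigma\cap(\beta-\Sigma)$; the case $\beta=0$ is trivial. The product is a coisometry
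\[
\bigoplus_{\beta'+\beta''=\beta}V_{\mu_n}(\beta')\otimes V_{\nu_n}(\beta'')\to V_{\mu_n+\nu_n}(\beta),
\]
and $r_n$ is its restriction to the summand with $\beta''=0$. Let $\beta''\neq0$. By the inductive hypothesis $\|\xi\cdot\xi_{\nu_n}\|\to1$, uniformly over unit vectors $\xi\in V_{\mu_n}(\beta')$. So the remaining terms of \eqref{eqsum} tend to $0$ uniformly. Since $\dim V_{\nu_n}(\beta'')$ is bounded, the norm of the product on this summand tends to $0$. It follows that $\|1-r_nr_n^*\|\to0$. The claim follows, as $r_n$ is injective.
\end{proof}

Taking $\mu_n=n\lambda$, $\nu_n=\lambda$ and using \eqref{eqmono} and \eqref{eqcone}, we obtain the following.

\begin{corollary}\label{corstab}
For each $\beta$ the number $M(\beta)=\sup_\mu\dim V_\mu(\beta)$ is finite, and $\dim V_\mu(\beta)=M(\beta)$ for large $\mu$.
\end{corollary}

\section{Decomposition of the tensor product}\label{sectensor}

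\begin{proposition}\label{proptensor}
We have $P'=P$. If $W$ is a representation of $\GG$ and $\sigma$ a representation of $L$, then for large $\mu$
\begin{gather}
V_\mu\otimes W\simeq\bigoplus_\nu\dim W[\nu]\cdot V_{\mu+\nu},\label{eqLR}\\
\dim\sigma\,\dim V_\mu^{\tp}=\sum_\nu\dim\sigma[\nu]\,\dim V_{\mu+\nu}^{\tp}.\label{eqLRtop}
\end{gather}
\end{proposition}

\begin{proof}
It suffices to verify the formulas along some subsequence of an arbitrary sequence $\mu_n\to\infty$. Put $X_n=V_{\mu_n}$. We first show that
\begin{equation}\label{eqpp}
\|p_{X_n\otimes W}-p_{X_n}\otimes1\|\to0.
\end{equation}
Let $A\colon X_n'\to X_n\otimes W$ be an isometric intertwiner with $X_n'$ irreducible, and write $A\xi=\sum_iA_i\xi\otimes\zeta_i$. Then $A'\eta=\sum_i\rho_i^{1/2}A_i^*\eta\otimes\ov{\zeta_i}$ defines an intertwiner $X_n\to X'_n\otimes\ov W$, whose norm is bounded in $n$. By Lemma \ref{lembasic} the sequence $(X_n')$ is regular and
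\[
(p_{X_n'}\otimes1)A'(1-p_{X_n})=(p_{X'_n}\otimes1)(1-p_{X'_n\otimes\ov W})A'\to0.
\]
Thus $(1-p_{X_n})A_i\,p_{X_n'}\to0$ for all $i$. Adding over the boundedly many summands of $X_n\otimes W$ we get $(1-p_{X_n}\otimes1)p_{X_n\otimes W}\to0$. Together with point 3) of Lemma \ref{lembasic} this proves \eqref{eqpp}.

Let $e\in\End_L(W)$ be a projection with range $\sigma$; every representation of $L$ arises in this way for some $W$. Let $Y_n\simeq\bigoplus_{\nu\in\Phi}m_\nu V_{\mu_n+\nu}$ be the range of $j_n(e)$. After passing to a subsequence, the multiplicities $m_\nu$ do not depend on $n$. By \eqref{eqpp} the projections onto $Y_n^{\tp}$ and $X_n^{\tp}\otimes\sigma$ are close, and both commute with $T$. So for large $n$ we have an equality of characters of $T$,
\[
\ch\sigma\cdot\ch V_{\mu_n}^{\tp}=\sum_\nu m_\nu\ch V_{\mu_n+\nu}^{\tp}.
\]
Divide by $e^{\mu_n}$ and let $n\to\infty$. Corollary \ref{corstab} gives an identity of formal series
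\[
\Bigl(\ch\sigma-\sum_\nu m_\nu e^\nu\Bigr)\sum_{\beta\in\Sigma,\ \ell(\beta)=0}M(\beta)e^{-\beta}=0.
\]
The second factor has leading term $1$, so $m_\nu=\dim\sigma[\nu]$. This proves \eqref{eqLRtop}, and for $e=1$ it proves \eqref{eqLR}. It also shows that all weights of $\sigma$ lie in $P'$.
\end{proof}

\begin{corollary}\label{corgrowth}
The number $\dim V_\mu$ is bounded by a polynomial in $|\mu|$. Consequently the algebra $\OO$ has polynomial growth.
\end{corollary}

\begin{proof}
We use the Harnack inequality for a symmetric, finitely supported, irreducible random walk on a lattice \cite[Theorem 6.3.9]{LL}. It states that if $\Omega'$ is a compact subset of a connected open set $\Omega$, then for large $n$ every nonnegative function $v$ which is harmonic on the lattice points of $n\Omega$ satisfies $v(x)\le Cv(y)$ for lattice points $x,y\in n\Omega'$, with $C$ independent of $n$ and $v$.

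Choose a self-conjugate $W$ whose weights generate $P$. By \eqref{eqLR} the function $v(\mu)=\dim V_\mu$, extended by zero, is harmonic on some set $k\lambda+P^+$ for the walk with step distribution $\dim W[\nu]/\dim W$. By \eqref{eqcone} we can take for $\Omega$ a small neighbourhood of the segment $\Omega'=[\lambda,2\lambda]$. Hence $v(2n\lambda)\le Cv(n\lambda)$. The first claim now follows from \eqref{eqmono} and \eqref{eqcone}. The second follows from the first, since the weights of $U^{\otimes n}$ have norm $O(n)$.
\end{proof}

\begin{proposition}\label{propirr}
For every $\mu\in P^+$ the representation $V_\mu^{\tp}$ of $L$ is irreducible, so it is equivalent to $\sigma_\mu$.
\end{proposition}

\begin{proof}
Let $D$ be the number of positive roots of $L$. Consider the quotient of the group algebra $\CC[P]$ by the ideal generated by all $\ch\sigma-\dim\sigma$. It is supported at $1\in T_\CC$, and the exponential map identifies it with the coinvariant algebra of the Weyl group of $L$. The latter vanishes in degrees above $D$ \cite{Che}, so $(e^\lambda-1)^{D+1}$ lies in the ideal. By \eqref{eqLRtop}, the differences of order $D+1$ of the sequence $\dim V_{n\lambda}^{\tp}$ vanish eventually. Thus $\dim V_{n\lambda}^{\tp}=O(n^D)$.

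Suppose that $V_\mu^{\tp}$ contains a highest weight vector $\eta$ for $L$ of weight $\mu-\beta$ with $\beta\ne0$. Multiplying by $\xi_{k\lambda-\mu}$ we may assume that $\mu=k\lambda$. For $ki\le n$ the product $\eta^i\cdot\xi_{(n-ki)\lambda}$ is a nonzero highest weight vector for $L$ in $V_{n\lambda}^{\tp}$, of weight $n\lambda-i\beta$. The weight $\lambda$ is strictly dominant for $L$, by \eqref{eqcone} and $P'=P$. So by the Weyl dimension formula there is $c>0$ with $\dim\sigma_{n\lambda-i\beta}\ge cn^D$ for all $i\le cn$. This gives $\dim V^{\tp}_{n\lambda}\ge c^2n^{D+1}$, a contradiction.
\end{proof}

Let $\mc T\subseteq\OO_0$ be the span of all $u_{\xi,\eta}$ with $\xi,\eta\in V_\mu^{\tp}$, $\mu\in P^+$. It is a subalgebra, because $V_\mu^{\tp}\otimes V_\nu^{\tp}\subseteq(V_\mu\otimes V_\nu)^{\tp}$. By Proposition \ref{propirr} it embeds into $\OO(L)$. Hence
\begin{equation}\label{eqT}
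\mc T\cap J=0\quad\text{and}\quad\mc T\text{ is commutative.}
\end{equation}

\section{Powers of the ideal $J$}\label{secJ}
\subsection{A regular sequence with one dimensional tops}

\begin{lemma}
There is $\kappa\in P^+$ such that $\dim V_\kappa^{\tp}=1$ and the sequence $(V_{n\kappa})$ is regular.
\end{lemma}

\begin{proof}
Let $P_1^+$ be the monoid of those $\nu\in P^+$ for which $\dim\sigma_\nu=1$. Take $\mu\in P^+$ and put $m=\dim\sigma_\mu$. The space $(V_\mu^{\tp})^{\otimes m}$ is the highest eigenspace of $\rho$ in $V_\mu^{\otimes m}$, so it is a direct sum of tops of irreducible summands. It contains the determinant of $\sigma_\mu$. By Proposition \ref{propirr} one of these summands is $V_\nu$ with $\nu\in P_1^+$, and $\delta_W(V_\nu)\le\delta_W(V_\mu)$ by Lemma \ref{lemdelta}. Thus $\inf_{\nu\in P_1^+}\delta_W(V_\nu)=0$ for every $W$.

Let $\kappa$ be the sum of finitely many elements of $P_1^+$ which generate the group $P_1^+-P_1^+$. For each $\nu\in P_1^+$ and large $n$ we have $n\kappa\in\nu+P^+$, and then $\delta_W(V_{n\kappa})\le\delta_W(V_\nu)$.
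\end{proof}

From now on we write $V_n=V_{n\kappa}$ and $\xi_n=\xi_{n\kappa}$. We put $a=u_{\xi_1,\xi_1}\in\mc T$, so that $a^n=u_{\xi_n,\xi_n}$. The subspace of $U$ of depth $s$ is denoted by $U\dep s$.

\begin{lemma}\label{lemQ}
The sequence $\gamma(V_n)=h(a^na^{*n})^{-1}$ is nondecreasing and bounded.
\end{lemma}

\begin{proof}
The equality follows from \eqref{eqorth} and monotonicity from \eqref{eqmono}. Let $V_n'$ be the orthogonal complement of $\xi_n$. The product is a coisometry from $(V_n'\otimes V_1)\oplus(\xi_n\otimes V_1')$ onto $V'_{n+1}$. By Lemma \ref{lembasic} there is $k$ such that for $n\ge k$ its norm on the second summand is less than $1$. It is then surjective on the first summand. Hence $V_n'=V_k'\cdot V_{n-k}$ for $n\ge k$.

Depths in $V_k'$ are at least $s_0$. By induction on $r$ it follows that, for $n\ge rk$, all vectors of $V_n$ of depth less than $rs_0$ lie in $V_{rk}\cdot\xi_{n-rk}$. So for every $n$ they span a space of dimension at most $\dim V_{rk}$. Therefore $\gamma(V_n)\le\sum_{r\ge1}e^{-(r-1)s_0}\dim V_{rk}$, which is finite by Corollary \ref{corgrowth}.
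\end{proof}

\begin{lemma}\label{lemk}
For each $s\ge0$ there is $k(s)$ with the following properties, for all $k\ge k(s)$.
\begin{enumerate}[label=\arabic*)]
\item For $s'\le s$ and all $m$, right multiplication by $\xi_m$ is a bijection $V_k\dep{s'}\to V_{k+m}\dep{s'}$ whose inverse has norm at most $2$.
\item There is an invertible operator $C$ on $V_k\dep s$ with $\xi_1\cdot\eta=(C\eta)\cdot\xi_1$. If $s>0$, its spectral radius is less than $1$.
\item For $\nu\in P^+$ and large $n$ we have $V_{n\kappa+\nu}\dep s=V_k\dep s\cdot V^{\tp}_{(n-k)\kappa+\nu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemQ}, $\gamma(V_{k+m})/\gamma(V_k)\to1$ as $k\to\infty$, uniformly in $m$. Since $V_1^{\tp}=\CC\xi_1$, only finitely many $\beta$ with $\ell(\beta)\le s$ satisfy $V_n(\beta)\neq0$ for some $n$. So 1) follows from Lemma \ref{lemcount} and Corollary \ref{corstab}.

The operator $C$ exists by 1), and it is injective as there are no zero divisors. We have $\xi_m\cdot\eta=(C^m\eta)\cdot\xi_m$. For $s>0$, Lemma \ref{lembasic} gives $\|C^m\eta\|\le2\|\xi_m\cdot\eta\|\to0$. This proves 2).

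For 3) consider the coisometry $\bigoplus_{s'\le s}V_n\dep{s'}\otimes V_\nu\dep{s-s'}\to V_{n\kappa+\nu}\dep s$. Let $s'<s$, $\xi\in V_n\dep{s'}$ and $\zeta\in V_\nu\dep{s-s'}$. By 1) we have $\|\xi\cdot\zeta\|\le2\|\xi\|\,\|\xi_{n-k}\cdot\zeta\|$, and the last factor tends to $0$. So for large $n$ the summand with $s'=s$ is mapped onto $V_{n\kappa+\nu}\dep s$. Finally $V_n\dep s=V_k\dep s\cdot\xi_{n-k}$.
\end{proof}

\subsection{Triangular decomposition}
For $\eta\in V_k\dep s$ put $b(\eta)=u_{\xi_k,\eta}\in\OO_s$ and $c(\eta)=u_{\eta,\xi_k}\in\OO_{-s}$. For $k\ge k(s)$ Lemma \ref{lemk} gives
\begin{equation}\label{eqC}
a\,b(\eta)=b(C\eta)\,a,\qquad a\,c(\eta)=c(C\eta)\,a.
\end{equation}
A \emph{monomial of type $(s',s'')$} is a product $c(\eta')b(\eta'')t$, where $t\in\mc T$, $\eta'\in V_k\dep{s'}$, $\eta''\in V_k\dep{s''}$ and $k\ge k(s'),k(s'')$.

\begin{proposition}\label{proptri}
For every $x\in\OO$ and large $n$, the element $a^nx$ is a sum of monomials.
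\end{proposition}

\begin{proof}
Let $x$ be a coefficient of $W$. Then $a^nx$ is a coefficient of $V_n\otimes W$ at vectors from $\xi_n\otimes W$. By Lemma \ref{lembasic} it is a sum of coefficients of representations $V_{n\kappa+\mu}$ at vectors of bounded depth, with $\mu$ in a finite set independent of $n$. So it is enough to prove the following claim. \emph{Let $s',s''$ be depths, and let $\mu\in P$ be such that $n\kappa+\mu\in P^+$ for large $n$. Then for large $n$ all $u_{\xi,\eta}$ with $\xi\in V_{n\kappa+\mu}\dep{s'}$ and $\eta\in V_{n\kappa+\mu}\dep{s''}$ are sums of monomials.}

We use induction on $s'+s''$. Fix $k\ge k(s'),k(s'')$ and put $Y=V_{(n-2k)\kappa+\mu}$. By points 2) and 3) of Lemma \ref{lemk} we may assume that
\[
\xi=\eta'\cdot\xi_k\cdot\tau',\qquad\eta=\xi_k\cdot\eta''\cdot\tau'',
\]
where $\eta'\in V_k\dep{s'}$, $\eta''\in V_k\dep{s''}$ and $\tau',\tau''\in Y^{\tp}$. The monomial $c(\eta')b(\eta'')u_{\tau',\tau''}$ is the coefficient of $V_k\otimes V_k\otimes Y$ at the vectors $\eta'\otimes\xi_k\otimes\tau'$ and $\xi_k\otimes\eta''\otimes\tau''$. Decompose this representation. The summand $V_{n\kappa+\mu}$ contributes $u_{\xi,\eta}$. The other summands are of the form $V_{n\kappa+\mu'}$, with $\mu'$ in a finite set independent of $n$. They satisfy $\ell(\mu')<\ell(\mu)$, because the highest eigenspace $\xi_k\otimes\xi_k\otimes Y^{\tp}$ of $\rho$ is irreducible under $L$. So they contribute coefficients at vectors of strictly smaller depths, to which the inductive hypothesis applies.
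\end{proof}

\begin{theorem}\label{thmJ}
\begin{enumerate}[label=\arabic*)]
\item $\bigcap_mJ^m=0$.
\item $\|a^nx\|\to0$ for every $x\in J$, in any $\mathrm{C}^*$-norm on $\OO$.
\item The space $\mc M=J/J\OO^+$ is finite dimensional.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mc B$ be the algebra generated by $\mc T$ and the spaces $b(V_k\dep s)$, $c(V_k\dep s)$ with $k\ge k(s)$. By \eqref{eqT} and \eqref{eqC} we have $a\mc B=\mc Ba$. Proposition \ref{proptri} then shows that $\{a^n\}$ is a left Ore set in $\OO$, and that $\OO$ embeds into the localisation $\OO_a=\bigcup_na^{-n}\mc B$. The automorphism $\Ad a$ of $\OO_a$ is locally finite. Let $\mc F_r$ be the sum of its generalised eigenspaces with eigenvalues of modulus at most $r$. Then
\[
\mc F_1=\OO_a,\qquad\mc F_r\mc F_{r'}\subseteq\mc F_{rr'},\qquad\bigcap_{r>0}\mc F_r=0.
\]
Monomials of type $(0,0)$ lie in $\mc T$. Every other monomial lies in $J$, and also in some $\mc F_r$ with $r<1$. Since $\mc T\cap J=0$, for $x\in J$ there are $n$ and $r<1$ such that $y=a^nx\in\mc B\cap\mc F_r$. In particular $x\in\mc F_r$. The ideal $J$ is finitely generated, so $J\subseteq\mc F_r$ for a single $r<1$, and 1) follows. Moreover $a^my=(\Ad a)^m(y)\,a^m$, where $(\Ad a)^m(y)\to0$ inside a finite dimensional subspace of $\mc B$. As $\|a\|\le1$, this proves 2).

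The space $\mc M$ is a graded left $\OO(L)$-module. We have $\mc M_0=0$ because $J_0\subseteq J^2$, and only finitely many $\mc M_s$ are nonzero because $J$ is finitely generated. Let $s>0$. By Lemma \ref{lemk} the image $\mc M'$ of $b(V_k\dep s)$ in $\mc M$ does not depend on $k\ge k(s)$. By \eqref{eqC}, $a\mc M'=\mc M'$. A monomial of degree $s$ either lies in $J^2\subseteq J\OO^+$ or has type $(0,s)$, so its class lies in $\mc M'$. Hence every element of $\mc M_s$ is mapped into $\mc M'$ by a power of $a$. But $a$ is invertible in $\OO(L)$, so $\mc M_s=\mc M'$. Negative degrees are treated in the same way, with $c$ in place of $b$.
\end{proof}

\section{Twisted derivations}\label{secder}
For $g\in L_\CC$, a \emph{$g$-derivation} is an element $E\in\UU$ with $\hD(E)=E\otimes1+g\otimes E$, that is,
\[
E(xy)=E(x)\eps(y)+g(x)E(y)\qquad(x,y\in\OO).
\]
Let $\mc D_g$ be the space of $g$-derivations which vanish on $\OO_0$. An element of $\mc D_g$ defines a functional on $\mc M$, which is a joint eigenvector of $\OO(L)$ with eigenvalue $g$. Conversely, let such a functional be given. Extend it by zero to $\OO_0$, which is possible as $\mc M_0=0$. Checking the displayed identity on homogeneous $x,y$ shows that the result lies in $\mc D_g$.

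By Theorem \ref{thmJ} the space $\bigoplus_g\mc D_g$ is therefore finite dimensional. Conjugation by $l\in L$ maps $\mc D_g$ onto $\mc D_{lgl^{-1}}$. Since $L$ is connected, $\mc D_g\ne0$ only for central $g$. The automorphism $\Ad\rho$ has no nonzero fixed vectors in $\mc D_g$, and the involution of $\UU$ maps $\mc D_g$ onto $\mc D_{g^*}$.

In each $\mc D_g$ decompose the part on which $\Ad\rho>1$ into irreducible representations of $L$, and choose bases of weight vectors in them. We obtain a finite family $E_i\in\mc D_{g_i}$, $i\in I$, with weights $\alpha_i$ satisfying $\ell(\alpha_i)>0$. The elements $E_i,E_i^*$ form a basis of $\bigoplus_g\mc D_g$.

\subsection{Generation}
The $*$-algebra $\UU_0$ generated by $L_\CC$ and the $E_i$ is a Hopf $*$-algebra. Its annihilator in $\OO$ defines a closed quantum subgroup $\HH\supseteq L$ of $\GG$, whose intertwiners are the maps commuting with $\UU_0$.

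\begin{lemma}\label{lemz}
The Woronowicz character $\rho_\HH$ of $\HH$ is equal to $\rho$.
\end{lemma}

\begin{proof}
The $*$-characters $\rho_\HH^{it}$ belong to $L$, so $z=\rho\rho_\HH^{-1}$ is a positive element of $L_\CC$. It commutes with $\UU_0$, because both $\rho$ and $\rho_\HH$ implement $\widehat S^2$ there. Conjugation by $z$ is a diagonalisable automorphism of $\OO$ which preserves $J$ and acts trivially on $\OO(L)$.

Each nonzero eigenspace of this automorphism in $\mc M^*$ is a finite dimensional $\OO(L)$-module, so it contains a nonzero element of some $\mc D_g\subseteq\UU_0$. Hence $z$ acts trivially on $\mc M$. An eigenspace $Z$ in $J/J^2$ with eigenvalue different from $1$ thus satisfies $Z=Z\OO(L)^+$. It is a right Hopf module over $\OO(L)$, hence free by the fundamental theorem on Hopf modules, and so $Z=0$.

It follows that $z$ acts trivially on all quotients $J^m/J^{m+1}$, and by Theorem \ref{thmJ} on $\OO$. In other words, $z$ is a positive scalar on every irreducible representation $X$ of $\GG$. The equalities $\Tr_X\rho=\Tr_X\rho^{-1}$ and $\Tr_X\rho_\HH=\Tr_X\rho_\HH^{-1}$ force this scalar to be $1$.
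\end{proof}

\begin{proposition}\label{propgen}
We have $\HH=\GG$.
\end{proposition}

\begin{proof}
Let $\mc N$ be the span of the coefficients $u_{\xi,\eta}$ with $\eta$ invariant under $\HH$. It is a unital $*$-subalgebra, and $\mathsf E=(\id\otimes h_\HH)\Delta$ is an $h$-preserving conditional expectation onto it. If $\mc N=\CC1$, then $\GG$ and $\HH$ have the same invariant vectors, hence the same intertwiners, and they coincide.

Choose an orthonormal eigenbasis of $\rho$ in $V_n$ which is compatible with a decomposition into irreducible representations of $\HH$ and whose first vector is $\xi_n$. Put $y=\sum_j\rho_1\rho_j\,u_{1j}^*u_{1j}$. By Lemma \ref{lemz} and the relations \eqref{eqorth} for $\HH$ we have $\sum_j\rho_j\,h_\HH(u_{kj}^*u_{k'j})=\delta_{kk'}\rho_k^{-1}$. Thus \eqref{eqKMS} gives $\mathsf E(y)=\sum_k\rho_1\rho_k^{-1}u_{1k}^*u_{1k}=1$. Using \eqref{eqKMS} again, for $x\in\mc N$ we get
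\[
h(xx^*)=h(xx^*y)=\sum_jh(u_{1j}\,xx^*\,u_{1j}^*)\ge h(a^nxx^*a^{*n}).
\]
Since $L\subseteq\HH$, we have $x-\eps(x)1\in J$. Let $n\to\infty$. Theorem \ref{thmJ} and Lemma \ref{lemQ} yield a constant $c>0$ with
\[
h(xx^*)\ge c\,|\eps(x)|^2\qquad(x\in\mc N).
\]
Suppose that $r$ inequivalent irreducible representations of $\GG$ contain $\HH$-invariant unit vectors $\eta_1,\dots,\eta_r$. These vectors are fixed by $\rho$. For $x=\sum_iu_{\eta_i,\eta_i}$ we have $\eps(x)=r$ and $h(xx^*)\le r$, so $r\le1/c$. Hence $\mc N$ is finite dimensional. It has no zero divisors, so $\mc N=\CC1$.
\end{proof}

\subsection{The root datum}
The antipode satisfies $\widehat S(E_i)=-g_i^{-1}E_i$, so $\rho E_i\rho^{-1}=\widehat S^2(E_i)=g_i^{-1}E_ig_i$. Therefore
\[
\alpha_i(g_i)=\alpha_i(\rho)^{-1}=q_i^2\quad\text{for some }q_i\in(0,1).
\]
Let $g_i=w_ik_i$ be the polar decomposition, with $w_i$ in the centre $Z(L)$ and $k_i$ positive and central.

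\begin{proposition}\label{proprel}
The weights $\alpha_i$ are characters of $L$, and $k_i=q_i^{H_i}$ with $H_i\in\Hom(P,\ZZ)$. Together with the simple roots and coroots of $L$, the pairs $(\alpha_i,H_i)$ form a base of a root datum on $P$. With $a_{ij}=\alpha_j(H_i)$ we have
\begin{equation}\label{eqsym}
q_i^{a_{ij}}=q_j^{a_{ji}},\qquad\alpha_i(w_i)=1,\qquad\alpha_i(w_j)\alpha_j(w_i)=1,
\end{equation}
and after rescaling the $E_i$,
\begin{equation}\label{eqEE}
E_iE_j^*-\alpha_j(g_i)^{-1}E_j^*E_i=\delta_{ij}(1-k_i^2).
\end{equation}
\end{proposition}

\begin{proof}
The element $E_j^*\in\mc D_{g_j^*}$ has weight $-\alpha_j$. Apply Lemma \ref{lemRosso} to the pair $E_i,E_j^*$ in both orders. We get integers $m,m'\ge0$ with
\[
\alpha_i(g_j^*)\,\alpha_j(g_i)^{-1}=q_i^{-2m}=q_j^{2m'}.
\]
This number is both at least $1$ and at most $1$, so
\begin{equation}\label{eqherm}
\alpha_j(g_i)=\ov{\alpha_i(g_j)}.
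\end{equation}
For $i\ne j$ apply Lemma \ref{lemRosso} to $E_i,E_j$. Together with \eqref{eqherm} it gives $\alpha_j(k_i)=q_i^{a_{ij}}$ for an integer $a_{ij}\le0$. Put $a_{ii}=2$. Then \eqref{eqsym} follows from \eqref{eqherm}. If $E_i$ and $E_j$ belong to the same irreducible representation of $L$, then $\alpha_j(k_i)=\alpha_i(k_i)$, so $i=j$. Hence each $\alpha_i$ is a character of $L$.

Let $D_{ij}$ be the left hand side of \eqref{eqEE}. By \eqref{eqherm} the mixed terms in $\hD(D_{ij})$ cancel, so $D_{ij}$ is a $g_ig_j^*$-derivation of weight $\alpha_i-\alpha_j$. We need the following observation: \emph{if $g\neq1$, then a $g$-derivation $D$ which commutes with $\rho$ is a multiple of $1-g$.} Indeed, $D$ vanishes on $\OO_s$ for $s\ne0$ and on $J^2$, hence on $J$. Since $\OO/J$ is commutative, $D(x)(\eps-g)(y)=D(y)(\eps-g)(x)$ for all $x,y$.

In particular $D_{ii}=c_i(1-k_i^2)$ with $c_i\in\RR$. Consider a representation on which $E_i\neq0$. Taking traces shows that $c_i\ne0$. The operator $E_i$ kills the eigenspace of the smallest eigenvalue $y_-$ of $k_i$, and $E_i^*$ kills that of the largest eigenvalue $y_+>y_-$. So $c_i(1-y_-^2)\ge0\ge c_i(1-y_+^2)$, whence $c_i>0$. Rescale $E_i$ so that $c_i=1$. Now $E_i,E_i^*,k_i$ satisfy the relations of $U_{q_i}(\mathfrak{sl}_2)$. By its representation theory $k_i=q_i^{H_i}$ with $H_i$ integral, and the reflection $\mu\mapsto\mu-\mu(H_i)\alpha_i$ permutes the weights of every representation of $\GG$.

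These reflections and the Weyl group of $L$ permute a finite generating subset of $P$. So they generate a finite group and preserve an inner product on $P\otimes\RR$. The $\alpha_i$ and the simple roots of $L$ lie in an open half-space and have pairwise nonpositive inner products. They are therefore linearly independent, and their Cartan matrix is of finite type. This gives the root datum.

Finally let $i\ne j$. If $\ell(\alpha_i)\ne\ell(\alpha_j)$, then $D_{ij}\in\mc D_{g_ig_j^*}$, and it vanishes because $\alpha_i-\alpha_j$ is not of the form $\pm\alpha_k$. Otherwise the observation applies, since $k_ik_j\ne1$ by linear independence of the coroots. As $1-g_ig_j^*$ has weight zero, again $D_{ij}=0$.
\end{proof}

\section{The main theorems}\label{secmain}

\begin{theorem}\label{main}
For a compact matrix quantum group $\GG$ the following conditions are equivalent:
\begin{enumerate}[label=\arabic*)]
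\item $\GG$ is coamenable, $\OO(\GG)$ has no zero divisors, and the Kac part of $\GG$ is a connected Lie group.
\item $\GG\simeq K_q^F$ for some $K,q,F$ as in Section \ref{secDJ}.
\end{enumerate}
In this case the Kac part of $\GG$ is $K_0$.
\end{theorem}

\begin{proof}
Assume 1). Let $K$ be the compact connected Lie group with the root datum of Proposition \ref{proprel}. Assign the parameter $q_i$ to $\alpha_i$ and the parameter $1$ to the simple roots of $L$. Then $K_0=L$.

Order the set $I$. The $\alpha_j$ are linearly independent characters of $L$, so there are $t_i\in Z(L)$ with $\alpha_j(t_i)=\alpha_j(w_i)$ for $j>i$ and $\alpha_j(t_i)=1$ for $j\le i$. By \eqref{eqsym},
\begin{equation}\label{eqt}
\alpha_j(t_i)\,\alpha_i(t_j)^{-1}=\alpha_j(w_i)=\alpha_i(w_j)^{-1}\qquad(i,j\in I).
\end{equation}
Put $e_i=E_it_i^{-1}$. Relations \eqref{eqEE} and \eqref{eqt} show that the $e_i$ satisfy \eqref{eqDJ}, and
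\[
\hD(e_i)=e_i\otimes t_i^{-1}+w_it_i^{-1}k_i\otimes e_i.
\]
Choose representatives of $P/Q$, including $0$, and let $F=1$ on pairs of representatives. Extend $F$ to $P\times P$ so that it is invariant under the roots of $L$ and
\[
F(\mu+\alpha_i,\nu)=\nu(t_i^{-1})F(\mu,\nu),\qquad F(\mu,\nu+\alpha_j)=\mu(w_jt_j^{-1})F(\mu,\nu).
\]
The two rules are compatible precisely because of \eqref{eqt}. They imply that $F(\mu,0)=F(0,\mu)=1$, that the coboundary of $F$ is $Q$-invariant in each variable, and that $\hD(e_i)=F\hD_q(e_i)F^*$.

Thus every representation of $\GG$ becomes a representation of $K_q^F$ on the same Hilbert space, compatibly with tensor products. By Proposition \ref{propgen} this functor is fully faithful. It sends $V_\mu$ to the irreducible representation with highest weight $\mu$. Let $Y$ be any irreducible representation of $K_q^F$, with highest weight $\mu$. For large $n$ we have $n\lambda+\mu\in P^+$ and $V_{n\lambda+\mu}\subseteq V_{n\lambda}\otimes Y$, so $Y\subseteq\ov{V_{n\lambda}}\otimes V_{n\lambda+\mu}$. Hence the functor is an equivalence, and $\GG\simeq K_q^F$ by Tannaka--Krein duality.

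The converse follows from known facts. The quantum group $K_q^F$ has the fusion rules and dimensions of $K$, so it is a compact matrix quantum group and satisfies the Kesten criterion. The algebra $\OO(K_q)$ has no zero divisors (see \cite[9.1.9]{Jos}), and the Kac part of $K_q$ is $K_0$ (see \cite[Lemma 4.10]{Tom}). Twisting by $F$ preserves the $P\times P$-graded vector space $\OO(K_q)$ and the character $\rho$, and it changes products of homogeneous elements by phases. As $P\times P$ can be ordered, it creates no zero divisors. It also preserves the subspace $J$. The phases are trivial on $\OO(K_0)$, because $F$ is invariant under the roots of $K_0$.
\end{proof}

\begin{theorem}\label{typeI}
Let $\GG$ be a compact matrix quantum group such that $\mathrm{C}^u(\GG)$ is of type I and $\OO(\GG)$ has no zero divisors. Assume that the finite dimensional irreducible representations of $\mathrm{C}^u(\GG)$ are characters and form a connected group. Then $\GG\simeq K_q^F$ for some $K,q,F$.
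\end{theorem}

\begin{proof}
A simple quotient of the reduced $\mathrm{C}^*$-algebra of $\GG$ is unital and of type I, hence a matrix algebra. By assumption it is one dimensional. A compact quantum group whose reduced $\mathrm{C}^*$-algebra has a character is coamenable \cite{BMT}.

Let $L$ be the Kac part. The von Neumann algebra $\mathrm{L}^\infty(L)$ is generated by a representation of $\mathrm{C}^u(\GG)$ and has a faithful normal tracial state. So it is finite and of type I, and its finite dimensional representations separate its points. Their restrictions to $\mathrm{C}^u(\GG)$ are sums of characters. Hence $\OO(L)$ is commutative and $L$ is the group of characters of $\mathrm{C}^u(\GG)$. Now apply Theorem \ref{main}.
\end{proof}

\section{Examples}
\subsection{The Kac part is a circle}
The proof of Theorem \ref{main} shows that $\GG$ is determined by $K$, $q$ and the elements $w_i\in Z(K_0)$ satisfying \eqref{eqsym}. If $L=\TT$, then $K$ is $\TT$, $SO(3)$ or $SU(2)$. In the last two cases there is a single $w_i$, which lies in the centre of $K$, and $w_i=-1\in SU(2)$ gives $SU_{-q}(2)$. So a coamenable compact matrix quantum group without zero divisors whose Kac part is a circle is one of
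\[
\TT,\qquad SO_q(3),\qquad SU_q(2),\qquad SU_{-q}(2)\qquad(0<q<1).
\]

\subsection{The hypotheses}
The dual of a finitely generated torsion-free nilpotent group is coamenable, and its Hopf algebra has no zero divisors. Hence a condition on the Kac part is necessary in Theorem \ref{main}. We do not know whether the absence of zero divisors follows from the other two conditions, nor whether connectedness of a classical Kac part is automatic.

The untwisted deformations $K_q$ satisfy the assumptions of Theorem \ref{typeI}, by the classification of irreducible representations in \cite{LS}. That theorem does not cover quantum groups with nonclassical Kac part, so it is not a description of all type I discrete quantum groups.

\section{Appendix}
Both lemmas are stated under the standing assumptions of Section \ref{sechw}. The first uses only that $L$ is a compact connected Lie group contained in $\GG$.

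\begin{lemma}\label{lemLie}
Let $\lambda$ be a dominant weight of $L$. There is a constant $C$ such that for large $k$ some representation $W\neq0$ of $\GG$ contains $\sigma_{k\lambda}$, after restriction to $L$, with multiplicity at least $k^{-C}\dim W$.
\end{lemma}

\begin{proof}
Let $U$ be the sum of the trivial and the fundamental representation of $\GG$. It is faithful on $L$. Put $\phi(l)=|\Tr_U(l)|^2/(\dim U)^2$, and let $|l|$ be the Riemannian distance from $l\in L$ to the identity. There are positive constants with $1-c_1|l|^2\le\phi(l)\le e^{-c_2|l|^2}$ and $\|\sigma_{k\lambda}(l)-1\|\le c_3k|l|$. In particular $\operatorname{Re}\Tr\sigma_{k\lambda}(l)\ge\frac12\dim\sigma_{k\lambda}$ for $|l|\le(2c_3k)^{-1}$.

Take $W=(U\otimes\ov U)^{\otimes k^3}$. The multiplicity of $\sigma_{k\lambda}$ divided by $\dim W$ is
\[
\int_L\phi(l)^{k^3}\operatorname{Re}\Tr\sigma_{k\lambda}(l)\,dl\ge\dim\sigma_{k\lambda}\,\bigl(c_4k^{-\frac32\dim L}-e^{-c_5k}\bigr)
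\]
for large $k$. The first term comes from the region $|l|\le k^{-3/2}$, and the second from $|l|>(2c_3k)^{-1}$.
\end{proof}

The second lemma transfers a result of Rosso \cite{Ros} (see also \cite{AS}) to our setting.

\begin{lemma}\label{lemRosso}
Let $Y_1\in\mc D_{f_1}$ and $Y_2\in\mc D_{f_2}$ be linearly independent weight vectors, with weights $\beta_1,\beta_2$. Put $p_{rs}=\beta_s(f_r)$. If $p_{11}$ is not a root of unity, then $p_{12}p_{21}=p_{11}^{-m}$ for an integer $m\ge0$.
\end{lemma}

\begin{proof}
Say that $u_{\xi,\eta}$ has biweight $(\mu,\nu)$ if $\xi$ has weight $\mu$ and $\eta$ has weight $\nu$. For each $\nu\in P$ there is $y\in\OO$ of biweight $(\nu,\nu)$ with $\eps(y)=1$, and $Y_r(xy)=Y_r(x)$ for $x\in J$. So we can choose $x_s\in J$ of biweight $(\beta_s,0)$ with $Y_r(x_s)=\delta_{rs}$. Elements of $L_\CC$ vanish on $J$, so the iterated coproduct gives
\[
(Y_{r_1}\cdots Y_{r_n})(x_{s_1}\cdots x_{s_n})=\sum_\pi\ \prod_{i<j,\ \pi(i)>\pi(j)}p_{r_ir_j},
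\]
where $\pi$ runs over the permutations with $s_{\pi(i)}=r_i$ for all $i$. This is the matrix of the quantum symmetriser of the braiding $v_r\otimes v_s\mapsto p_{rs}v_s\otimes v_r$. Its rank is the dimension of the $n$-th component of the corresponding Nichols algebra. By Corollary \ref{corgrowth} this Nichols algebra has polynomial growth.

The conclusion is now Rosso's lemma, whose proof we recall. The elements $y_k=(\operatorname{ad}v_1)^kv_2$ and the standard skew derivations of the Nichols algebra satisfy
\[
\partial_1y_k=0,\qquad\partial_2y_k=\prod_{m=0}^{k-1}(1-p_{11}^mp_{12}p_{21})\,v_1^k.
\]
Suppose that none of these factors vanishes, and let $k_1<\dots<k_r\le k$. Then $\partial_1^k\partial_2$ kills $y_{k_1}\cdots y_{k_r}$ if $k_r<k$, and sends it to a nonzero multiple of $y_{k_1}\cdots y_{k_{r-1}}$ if $k_r=k$. So all such products are linearly independent. This gives $2^n$ independent elements of degree at most $n^2$, contradicting polynomial growth.
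\end{proof}

\end{document}
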